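\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\ICG}{\mathsf{ICG}}
\newcommand{\G}{\mathsf G}
\newcommand{\F}{\mathsf F}
\newcommand{\T}{\mathsf T}
\newcommand{\A}{\mathsf A}
\newcommand{\E}{\mathsf E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\val}{\mathrm{val}}

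\begin{document}

\title{Higher genus Grothendieck-Teichm\"uller Lie algebras after adding two handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the graph complexes of surfaces of genus $g$ and $g+2$ in all weights at once. In degree zero, we show that the Grothendieck-Teichm\"uller Lie algebra of genus $g\geq2$ consists exactly of those symplectic derivations which are generated by tripods in genus $g+2$. In positive degrees the cohomology grows at least exponentially with the weight, and we show that all of it dies in genus $g+2$. We also prove that, for $g\geq7$, the kernel of the Johnson homomorphism on Hain's Lie algebra dies in genus $g+5$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The configuration spaces of points on a closed surface of genus $g$ have rational models built from decorated graphs (\cite{CW}, \cite{CIW}). Felder \cite{Felder} showed that the deformations of these models are governed, up to one class, by a dg Lie algebra $\fsp'\ltimes\GC_{(g)}$ of connected graphs. He identified its cohomology in degree zero with a space $\fr_{(g)}$ cut out by explicit equations, the Grothendieck-Teichm\"uller Lie algebra of genus $g$. Two basic questions are left open there. The first is a conjecture, which Felder learned from Alekseev, that $\fr_{(g)}$ is generated by the symplectic Lie algebra and the tripods, i.e.\ the graphs with one vertex and three decorations. For $g\geq3$ this would say that all of $\fr_{(g)}$ comes from the mapping class group. The second is to understand the cohomology in positive degrees.

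We work with the variant $\GC_g:=\GC_{(g),1}$ of \cite{FNW}, which belongs to the surface with one boundary component. It comes with stabilization maps $\GC_g\subset\GC_{g+1}$, and it determines the cohomology of the closed version (see Corollary \ref{cor:closed}). It is graded by a weight $W\geq1$. Taking the tree part of a cocycle gives inclusions
\[
\fm_g\ \subset\ \fr_g:=H^0(\GC_g)\ \subset\ \fh_g .
\]
Here $\fh_g$ is the Lie algebra of symplectic derivations of positive weight of the free Lie algebra on $2g$ generators, and $\fm_g$ is the subalgebra generated by tripods. By Hain's work \cite{Hain97}, $\fm_g$ is the rational image of the Johnson homomorphisms when $g\geq3$. For $g\geq4$ let $\fu_g$ be the graded Lie algebra of the unipotent radical of the relative completion of the mapping class group. It surjects onto $\fm_g$.

So far the picture has been understood when the genus is large compared to the weight. Felder, Naef and Willwacher \cite{FNW} proved that $H^{>0}(\GC_g)$ vanishes in weight $W$ if $g\geq W+2$, and that $\fu_g\to\fr_g$ is an isomorphism in weight $W$ if $g\geq3W\geq6$. Naef and Willwacher \cite{NW} deduced that $\fu_g\to\fh_g$ is injective in this range, improving a theorem of Kupers and Randal-Williams \cite{KRW}. For a fixed surface these results cover finitely many weights. To apply them in higher weight one has to add a number of handles which grows linearly with the weight.

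In this paper we show that a fixed number of handles suffices in all weights. Our first result determines the Grothendieck-Teichm\"uller Lie algebra in terms of tripods.

\begin{thm}\label{thm:one}
For every $g\geq2$, and in all weights,
\[
H^0(\GC_g)=\fh_g\cap\fm_{g+2}.
\]
\end{thm}

The second result concerns positive degrees.

\begin{thm}\label{thm:two}
For every $g\geq1$ and every $k>0$, the map $H^k(\GC_g)\to H^k(\GC_{g+2})$ is zero.
\end{thm}

There is a great deal of cohomology to be killed. For every $g\geq2$, the weight $W$ part of $H^{>0}(\GC_g)$ has dimension at least $g^W$ for all large $W$ (Proposition \ref{prop:size}). The third result describes the relations among tripods.

\begin{thm}\label{thm:three}
For every $g\geq7$, the kernel of the Johnson homomorphism $\fu_g\to\fh_g$ equals the kernel of the stabilization map $\fu_g\to\fu_{g+5}$.
\end{thm}

The proofs combine two constructions. The first is a chain level version of dragging one foot of a new handle around the surface. It shows that, after one stabilization, all the classes in question become invariant under the symplectic group. The second is a transfer. It writes such an invariant class in terms of graphs with one additional decoration, to which the first construction applies again.

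\begin{rem}
We do not prove the tripod conjecture without stabilization, nor Enriquez' generation conjecture in genus one \cite{Enriquez}. We also do not know whether the numbers two and five are optimal.
\end{rem}

\begin{rem}
Several ingredients have precedents. Lemma \ref{lem:icg} is the standard argument for graphs with an external vertex (\cite{LV}, \cite{SW}, \cite{FNW}). The Bernoulli series in Section \ref{sec:handle} is the one which relates genus zero to genus one in \cite{CEE} and \cite{Enriquez}. Our lift of it to graphs is close in spirit to the homotopy commutative model of the interval \cite{CG}. The transfer is a graphical form of pulling back to the universal curve and integrating against the $\psi$-class, as in \cite{CGP}. The observation that the kernel of a monodromy action commutes with point pushing is familiar from the congruence subgroup problem \cite{Asada}.
\end{rem}

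\subsection{Structure of the paper}
Section \ref{sec:prel} fixes notation and states the results we quote. In Section \ref{sec:aux} we recall graphs with an external vertex, and in Section \ref{sec:handle} we replace that vertex by the foot of a handle. Section \ref{sec:transfer} contains the transfer. The main theorems are proved in Sections \ref{sec:proof} and \ref{sec:kernel}. The last section treats closed surfaces and the size of the cohomology.

\section{Preliminaries}\label{sec:prel}

\subsection{Notations and conventions}
We work over $\Q$ with cohomological gradings. Weight graded objects are direct sums of their components, and a hat denotes the completion in the weight. We write $\LL(V)$ for the free Lie algebra on $V$. The symplectic space $H_g$ has basis $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ with $\langle\alpha_i,\beta_i\rangle=1$. The span of $\alpha_i$ and $\beta_i$ is called the $i$-th handle. We abbreviate $\Sp_g=\Sp(H_g)$ and $\fsp_g=\fsp(H_g)$.

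\subsection{Graph complexes}
Let $V$ be a graded vector space in degrees $-1$ and $0$, with a possibly degenerate alternating form on its part of degree $-1$. Let $\F(V)$ be spanned by graphs without tadpoles, not necessarily connected, whose vertices carry decorations in $V$. The valence of a vertex counts half-edges and decorations, and must be at least three. Vertices have degree $2$ and edges have degree $-1$. The odd objects are ordered up to sign. In particular, a graph vanishes if it has a double edge, or a vertex carrying the same odd decoration twice.

The differential is $d=d_s+d_p$. The operator $d_s$ splits a vertex in all admissible ways. The operator $d_p$ replaces two decorations $x,y$ on different vertices by an edge, with coefficient $\langle x,y\rangle$. Both preserve the weight
\[
W=\sum_v(\val(v)-2).
\]
Disjoint union makes $\F(V)$ a graded commutative algebra, on which $d_s$ is a derivation and $d_p$ is an operator of order two. The connected graphs, with degrees raised by one, form the dg Lie algebra $\GC(V)$. Its bracket is, up to the sign of the shift, the connected part of $d_p(\gamma\gamma')$. Placing $H_g$ in degree $-1$, we put $\GC_g=\GC(H_g)$.

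\subsection{Trees}
Trivalent trees modulo the image of $d_s$ are Lie trees, i.e.\ they are subject to antisymmetry and the IHX relation. For Lie words $p,q$ we write $(p,q)$ for the tree obtained by joining their roots. Thus $(p,q)=(q,p)$ and $([p,q],r)=(p,[q,r])$. A tree acts on $\LL(H_g)$ by the derivation
\[
v\mapsto\sum\langle x,v\rangle\,q\qquad(v\in H_g),
\]
where the sum is over all ways of writing it as $(x,q)$ with $x$ a leaf. This derivation kills $\sum_i[\alpha_i,\beta_i]$. The bracket of two trees is obtained by applying the first to the leaves of the second. The trees $(x,y)$ with two leaves form $\fsp_g$, and the others form $\fh_g$. The tripods span the weight one part $\Lambda^3H_g$.

\begin{prop}[\cite{FNW}; see \cite{NW}, Section 3.1]\label{prop:loops}
The $d_s$-cohomology of the trees in $\GC_g$ is $\fh_g$, in degree zero. The $d_s$-cohomology of the graphs of loop order $\ell\geq1$ vanishes in degrees $\leq0$.
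\end{prop}

It follows that $H^{<0}(\GC_g)=0$, and that $\fr_g=H^0(\GC_g)$ embeds into $\fh_g$. Tripods are cocycles, so $\fm_g\subset\fr_g$.

\begin{lemma}\label{lem:cap}
For $g\leq h$ we have $\fr_g=\fh_g\cap\fr_h$.
\end{lemma}

\begin{proof}
With respect to $d_s$, the quotient $\GC_h/\GC_g$ is a direct summand of $\GC_h$. By Proposition \ref{prop:loops}, $H^0(\GC_h/\GC_g)$ therefore embeds into $\fh_h/\fh_g$. Now use the long exact sequence.
\end{proof}

\subsection{Hain's Lie algebra}
Let $R_g$ be the kernel of the bracket $\Lambda^2\Lambda^3H_g\to\fh_g$. Let $\T_g$ be the free graded Lie algebra on $\Lambda^3H_g$ in degree $0$ and a copy $sR_g$ of $R_g$ in degree $-1$, with differential $d(sr)=r$. Put
\[
\fu_g=H^0(\T_g),\qquad \fn_g=\ker(\fu_g\to\fh_g).
\]
By construction $\fn_g$ vanishes in weights one and two.

The part of $\GC_g$ of weight two and negative degree is spanned by the graphs with one vertex and four decorations, which have degree $-1$. By Proposition \ref{prop:loops}, the image of $r\in R_g$ in $\GC_g$ equals $d\eta_r$ for a unique combination $\eta_r$ of these. Sending $sr$ to $\eta_r$ defines a morphism of dg Lie algebras
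\[
\iota:\T_g\to\GC_g,
\]
which is equivariant and commutes with stabilization.

Let $\Gamma_g$ be the mapping class group of the surface $\Sigma_{g,1}$ with one boundary component. Let $\fg_g$ be the Lie algebra of its completion relative to $\Sp_g$, filtered by the lower central series of the pronilpotent radical.

\begin{thm}[Hain \cite{Hain97}; \cite{Hain20}, Section 1.4 and Theorem 8.2]\label{thm:hain}
Let $g\geq3$. The associated graded of $\fg_g$ is the semi-direct product of $\fsp_g$ and a Lie algebra generated by its weight one part, which the Johnson homomorphism identifies with $\Lambda^3H_g$. For $g\geq4$ this Lie algebra is $\fu_g$. Moreover, $\fg_g$ and the Malcev Lie algebra of $\pi_1(\Sigma_{g,1})$ are isomorphic to their completed associated gradeds. The isomorphisms can be chosen to induce the identity on associated gradeds and to respect the action of the first Lie algebra on the second.
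\end{thm}

\section{An auxiliary complex -- graphs with an external vertex}\label{sec:aux}

Let $V$ be concentrated in degree $-1$. Let $\G(V)$ be spanned by connected graphs as above which in addition have one external vertex $*$. This vertex has degree zero and arbitrary valence. It may carry decorations, but no tadpoles. The operator $d_s$ now also splits off an internal vertex, of valence at least three, from $*$.

Every graph is obtained by gluing its internally connected components at $*$, where a decoration of $*$ counts as a component. Hence $\G(V)=S^c(\ICG(V)[1])$, with $\ICG(V)$ spanned by the internally connected graphs. The differential is a coderivation, so that $\ICG(V)$ is an $L_\infty$-algebra. Let $\G_1\subset\G(V)$ be the subcomplex in which $*$ has one edge and no decoration. Its graphs are internally connected.

\begin{lemma}\label{lem:icg}
The cohomology of $\ICG(V)$ is concentrated in degree zero. It is the free Lie algebra generated by the graphs which consist of a single decoration at $*$.
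\end{lemma}

\begin{proof}
Write $\G(V)=\Q\oplus V\oplus\G_1\oplus\G_{\geq2}$, where the last summand is spanned by the graphs in which $*$ has valence at least two. The component $\G_{\geq2}\to\G_1$ of $d$ moves everything from $*$ to a new internal vertex. It is an isomorphism, so the subcomplex $\G_1\oplus\G_{\geq2}$ is acyclic. Thus the inclusion of the subcoalgebra $\Q\oplus V$, in which $V$ is primitive, is a quasi-isomorphism. It respects the positive grading by $2(\#\text{edges}-\#\text{internal vertices})+\#\text{decorations}$. The statement follows by passing to cobar constructions.
\end{proof}

Let $\fk_g$ be the span of the Lie trees with leaves in $H_g\oplus\Q t$ and at least one leaf $t$. It is a Lie algebra whose bracket is the sum of two operations. The first pairs two leaves in $H_g$. The second joins a leaf $t$ of each tree at a new vertex, which receives a new leaf $t$. The element $(t,t)$ is central. Let $\fp_g\subset\fk_g$ be the subalgebra generated by $(t,t)$ and the trees $(x,t)$ with $x\in H_g$. The part linear in $t$ of a Lie word in the $(x,t)$ is, up to sign, the same Lie word with root $t$. Therefore
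\begin{equation}\label{eq:p}
\fp_g\cong\LL(H_g)\times\Q(t,t).
\end{equation}
Tripods act on $\fk_g$ by derivations. They preserve $\fp_g$, since $([x,y],t)\in\fp_g$.

Cut an internally connected graph open at $*$ and label the loose ends by $t$. Modulo graphs with loops, the differential of $\ICG(H_g)$ becomes the splitting of internal vertices, and the binary bracket becomes that of $\fk_g/\Q(t,t)$. We use this to fix the signs in the latter. Lemma \ref{lem:icg} now gives the following.

\begin{cor}\label{cor:tree}
The tree part of any cocycle of degree zero in $\ICG(H_g)$ lies in $\fp_g$.
\end{cor}

\section{Attaching a handle}\label{sec:handle}

In this section we write $H_{g+1}=H_g\oplus K$, where $K$ has the basis $a=\alpha_{g+1}$, $b=\beta_{g+1}$.

\subsection{The tree level}

\begin{lemma}\label{lem:bern}
Let $\epsilon=\pm1$, and let $w,w'$ be two further letters which pair trivially with everything. There is exactly one series $f(z)\in1+z\Q[[z]]$ such that $\mu=f(\ad_b)a$ satisfies
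\begin{equation}\label{eq:moment}
[(w,\mu),(w',\mu)]=\epsilon\,([w,w'],\mu).
\end{equation}
The solutions for the two signs are $z/(e^z-1)$ and $z/(1-e^{-z})$. In particular, the coefficient of $z^n$ in $f$ vanishes for odd $n\geq3$.
\end{lemma}

\begin{proof}
We have $(w,\mu)=(a,f(-\ad_b)w)$, and trees linear in $a$ have the same brackets as the derivations which they induce on $\LL(b,w,w')$. For the two given series, $b\mapsto f(-\ad_b)w$ is the left, respectively right, invariant vector field in exponential coordinates. These satisfy \eqref{eq:moment} with opposite signs.

Suppose that two solutions for the same sign first differ in order $k\geq1$. Then $\partial_w\ad_b^kw'=\partial_{w'}\ad_b^kw$, where $\partial_w$ is the derivation $b\mapsto w$. Write each side as a noncommutative polynomial in $\ad_b,\ad_w$ applied to $w'$, and abelianize the polynomial. The left side gives $k\,\ad_b^{k-1}\ad_w$ and the right side gives $-\ad_b^{k-1}\ad_w$, a contradiction.
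\end{proof}

From now on let $\mu=\frac{\ad_b}{e^{\ad_b}-1}a$. By \eqref{eq:moment}, one of the two substitutions $t\mapsto\pm\mu$ is a Lie algebra morphism
\[
\chi:\fk_g\to\fsp_{g+1}\ltimes\widehat\fh_{g+1}.
\]
It commutes with the action of $\fh_g$.

\begin{lemma}\label{lem:chi}
For $g\geq2$ we have $\chi(\fp_g)\subset\fsp_{g+1}\ltimes\widehat\fm_{g+1}$.
\end{lemma}

\begin{proof}
We first treat the generators $(x,\mu)$. By equivariance we may take $x=\alpha_1$. The terms of $(\alpha_1,\mu)$ of weight zero and one are an element of $\fsp_{g+1}$ and a tripod. The other terms are multiples of
\[
Y=(\ad_b^m\alpha_1,[a,b])\qquad\text{with $m$ odd.}
\]

A combination of the trees $(x,\ad_b^ky)$, with $x,y\in H_g$, kills $b$ and acts on $H_g$ as $\ad_b^k\circ A$. We denote it by $E_k(A)$. Here $A$ ranges over the self-adjoint endomorphisms of $H_g$ if $k$ is odd, and over $\fsp_g$ if $k$ is even. The $E_1(A)$ are combinations of tripods, and $[E_k(A),E_l(B)]=E_{k+l}([A,B])$. Since $g\geq2$, the space $\fq$ of traceless self-adjoint endomorphisms satisfies $[\fq,\fq]=\fsp_g$ and $[\fq,\fsp_g]=\fq$. Hence $E_m(A)\in\fm_{g+1}$ for all $A\in\fq$.

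Let $\theta=(\alpha_2,[\alpha_1,\beta_2])$. Let $\theta_1,\theta_2,\theta_3$ be obtained from $\theta$ by applying $\ad_b^m$ to the leaf $\alpha_1$, $\alpha_2$, $\beta_2$, respectively. With $p_i$ the projection onto the $i$-th handle, we have
\[
\theta_1=\ad_{E_1(p_1)}^m\theta\in\fm_{g+1},\qquad
\theta_1-\theta_2-\theta_3=[E_m(p_1-p_2),\theta]\in\fm_{g+1}.
\]
The tree $E=(\alpha_1,\ad_b^m\beta_2)$ lies in $E_m(\fq)$. It sends $\beta_1$ to $\ad_b^m\beta_2$ and $\alpha_2$ to $\ad_b^m\alpha_1$, and it kills the other basis vectors of $H_g$. As it also kills the symplectic element, it sends $[a,b]$ to $-[\alpha_1,\ad_b^m\beta_2]-[\ad_b^m\alpha_1,\beta_2]$. Thus
\[
[E,(\alpha_2,[a,b])]=Y-\theta_3-\theta_1
\]
lies in $\fm_{g+1}$. Replacing $\alpha_2,\beta_2$ by $\beta_2,-\alpha_2$ shows the same for $Y-\theta_2-\theta_1$. Adding the two, we find $Y\in\fm_{g+1}$.

Finally, $[(\alpha_1,\mu),(\beta_1,\mu)]=\pm(\mu,\mu)\pm([\alpha_1,\beta_1],\mu)$, and the last term is the bracket of a tripod with $(\alpha_2,\mu)$. This takes care of the generator $(\mu,\mu)$.
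\end{proof}

\subsection{The chain level}
We now lift the substitution $t\mapsto\mu$ to a morphism of complexes. Let $V$ be as in Section \ref{sec:aux}, and let $\G^\circ(V)\subset\G(V)$ be the subcomplex in which $*$ carries no decoration. Let $c$ be a new decoration of degree zero. A graph $\psi\in\F(K\oplus\Q c)$ defines a linear map of degree $|\psi|$,
\[
\Phi_\psi:\G^\circ(V)\to\F(V\oplus K),
\]
as follows. Place $\psi$ to the left of $u\in\G^\circ(V)$, and sum over all injections from the set of decorations $c$ of $\psi$ to the set of edges of $u$ at $*$. Detach each chosen edge from $*$ and attach it in place of the corresponding $c$. Replace each remaining edge at $*$ by a decoration $a$ at its internal end, and delete $*$. All odd objects keep their positions in the ordering.

\begin{lemma}\label{lem:D}
We have $d\,\Phi_\psi-(-1)^{|\psi|}\Phi_\psi\,d=\Phi_{D\psi}$, where
\[
D\psi=d\psi+\kappa\psi+Q\psi+\nu\psi .
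\]
Here, up to fixed signs, $\kappa$ is the derivation which turns a decoration $b$ into $c$; $Q$ is the derivation which replaces a decoration $c$ by an edge to a new vertex decorated by $\sum_{j\geq2}c^j/j!$; and $\nu$ is the single vertex decorated by $a\sum_{j\geq2}c^j/j!$. Moreover, $D^2=0$.
\end{lemma}

\begin{proof}
Splitting an internal vertex of $u$, or pairing two of its decorations, contributes equally to both terms of the commutator. The remaining terms of $d\Phi_\psi(u)$ are of two kinds. Those which act on $\psi$ alone give $d\psi$. Those which pair a $b$ of $\psi$ with one of the new decorations $a$ give $\kappa\psi$.

The remaining terms of $\Phi_\psi(du)$ split off a vertex which takes $j\geq2$ edges from $*$. The new edge at $*$ is then either attached to $\psi$, which gives $Q\psi$, or turned into an $a$, which gives $\nu\psi$.

It follows that $\Phi_{D^2\psi}=0$ for every $V$. But a series $\psi$ is determined by the maps $\Phi_\psi$. Indeed, let $u$ consist of $j$ vertices, each with one edge to $*$ and two decorations, the $2j$ decorations being linearly independent. The terms of $\Phi_\psi(u)$ in which none of these vertices carries an $a$ recover the part of $\psi$ with $j$ decorations $c$. Hence $D^2=0$.
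\end{proof}

Let $\A\subset\F(K\oplus\Q c)$ be spanned by the connected graphs with
\[
\text{loop order}+\#\{\text{decorations }a\}=1 .
\]
These are the trees with one $a$ and the one-loop graphs with no $a$.

\begin{prop}\label{prop:phi}
There is an element $\phi\in\widehat\A$ of degree zero such that $De^\phi=0$ and every graph in $\phi$ has a decoration $c$.
\end{prop}

\begin{proof}
For $\phi$ of degree zero we have $De^\phi=M(\phi)e^\phi$, where
\[
M(\phi)=\nu+(d+\kappa+Q)\phi+\tfrac12\{\phi,\phi\}
\]
and $\{\phi,\phi\}$ is the connected part of $d_p(\phi^2)$. If $\phi\in\widehat\A$, then $M(\phi)\in\widehat\A$. The part of $D$ which preserves the weight is $D_0=d+\kappa$, and the other parts raise it. In particular $D_0^2=0$.

We claim that $(\A,D_0)$ is acyclic. Let $h$ be the derivation which turns a $c$ into a $b$. Up to a fixed sign, $\kappa h+h\kappa$ multiplies a graph by its number of decorations $b$ and $c$, and this number is positive on $\A$. So $(\A,\kappa)$ is acyclic. Since $d$ raises the number of edges, $\kappa$ preserves it, and $\A$ is finite dimensional in each weight, the claim follows.

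Suppose that $M(\phi)$ starts in weight $W$, with leading term $M_W$. The equation $D(M(\phi)e^\phi)=0$ gives $D_0M_W=0$. Subtracting a $D_0$-primitive of $M_W$ from $\phi$ removes this term. Starting from $\phi=0$, we obtain by induction a solution of $M(\phi)=0$.

It remains to show that the part $\zeta$ of $\phi$ without $c$ vanishes. No vertex can carry two decorations $b$. This has two consequences for the non-zero graphs in $\A$.
\begin{itemize}
\item A graph without $c$ is a wheel, i.e.\ a cycle of $n\geq3$ vertices, each decorated by one $b$. It has degree zero and weight $n$. For even $n$ it vanishes, since the reflection through two opposite vertices is an odd symmetry.
\item A tree with one $c$ is a path $C_n$ of $n\geq1$ vertices, each decorated by one $b$, with $a$ and $c$ at the two ends. It has weight $n$.
\end{itemize}

Put $\Phi=\Phi_{e^\phi}$, which is a chain map by Lemma \ref{lem:D}. Modulo graphs with loops, it sends a trivalent tree $(w,t)\in\G_1$ to $(w,f(\ad_b)a)$, where $f(0)=1$ and the coefficient of $z^n$ in $f$ is, up to sign, that of $C_n$ in $\phi$. Let $u=(w,t)$ and $u'=(w',t)$, where $w=[x,y]$ and $w'=[x',y']$ for four independent decorations with zero pairing. Glue $u$ and $u'$ at $*$. The differential of the result is $\pm([w,w'],t)$. Hence the equation $d\Phi(uu')=\Phi d(uu')$, restricted to trivalent trees modulo IHX, is \eqref{eq:moment} for some sign $\epsilon$. The elements $b,w,w'$ generate a free Lie algebra, so Lemma \ref{lem:bern} applies. It shows that $C_n$ does not occur in $\phi$ for odd $n\geq3$.

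Now assume that $\zeta\neq0$, and let $\zeta_n$ be its term of lowest weight. Then $n\geq3$ is odd. Consider the part of $M(\phi)=0$ of weight $n$ with one loop and one $c$. Neither $\nu$ nor $Q\phi$ contributes, as their graphs have at least two decorations $c$. The bracket could only contribute through wheels of lower weight, and $d_p\phi$ only through $C_n$. So the equation reads
\[
\kappa\zeta_n+d_s\phi'=0,
\]
where $\phi'$ is a combination of one-loop graphs with one $c$. Apply $h$, which anticommutes with $d_s$. We get $n\zeta_n=\pm d_sh\phi'$. But $h\phi'$ has no $c$ and has degree $-1$, so it is zero. This is a contradiction.
\end{proof}

\subsection{Graphs with one new decoration}
Let $\GC_g^a\subset\GC_{g+1}$ be the subcomplex spanned by the graphs with exactly one decoration $a$ and no decoration $b$.

\begin{prop}\label{prop:key}
The map $H^k(\GC_g^a)\to H^k(\GC_{g+1})$ is zero for $k>0$. For $k=0$ and $g\geq2$, its image lies in $\fm_{g+1}$.
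\end{prop}

\begin{proof}
Let $u\in\GC_g^a$ be a cocycle of degree $k$, homogeneous in the weight. Replacing $a$ by an edge to $*$ turns it into a cocycle $\tilde u\in\ICG(H_g)$ of degree $k$.

Suppose that $k>0$. By Lemma \ref{lem:icg} we have $\tilde u=d\xi$. We may assume that $\xi$ has no decoration at $*$, since the internally connected graphs with such a decoration are closed. Every graph in $\phi$ has a $c$, so the chain map $\Phi=\Phi_{e^\phi}$ sends internally connected graphs to connected ones. Hence $\Phi(\tilde u)$ is exact in $\widehat\GC_{g+1}$. Its term of lowest weight is $u$, which is therefore exact as well.

Suppose that $k=0$, and let $(w,a)$ be the tree part of $u$. By Corollary \ref{cor:tree}, $(w,t)\in\fp_g$. By Lemma \ref{lem:chi}, $(w,\mu)\in\widehat\fm_{g+1}$. Its term of lowest weight is $(w,a)$.
\end{proof}

There is a similar statement for relations. We let $\T_g^0=\LL(\Lambda^3H_g)$ act on $\fsp_{g+1}\ltimes\fu_{g+1}$ by brackets.

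\begin{prop}\label{prop:push}
Let $g\geq3$. Let $P_i$ be elements of weight $k\geq2$ in the enveloping algebra of $\T_g^0$, and let $x_i\in H_g$. If $\sum_iP_i\cdot x_i=0$ in $\LL(H_g)$, then $\sum_iP_i\cdot(x_i,a)=0$ in $\fu_{g+1}$.
\end{prop}

\begin{proof}
Let $\Pi\cong\pi_1(\Sigma_{g,1})\times\mathbb Z$ be the fundamental group of the unit tangent bundle of $\Sigma_{g,1}$, based at the boundary. Attach a tube to two discs near the boundary, so that its meridian has homology class $a$. Pushing one of the discs around $\Sigma_{g,1}$ defines a $\Gamma_g$-equivariant homomorphism $\Pi\to\Gamma_{g+1}$.

Its image fixes $a$ and acts trivially on $a^\perp/\Q a$. So it lies in a prounipotent subgroup of the relative completion of $\Gamma_{g+1}$, and we obtain a morphism $F$ from the Malcev Lie algebra of $\Pi$ to $\fg_{g+1}$. It is $\fg_g$-equivariant, because $\Gamma_g$ is Zariski dense in its completion. The push along a simple loop of class $x$ is a product of opposite Dehn twists along curves of classes $x$ and $x\pm a$, up to twists along the meridian. Hence, if $\tilde x$ has class $x\in H_g$, the image of $F(\tilde x)$ in $\fsp_{g+1}$ is a fixed sign times $(x,a)$, plus a multiple of $(a,a)$.

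Lift the tripods and the $x_i$ by the isomorphisms of Theorem \ref{thm:hain}. The resulting lifts satisfy $\sum_i\tilde P_i\cdot\tilde x_i=0$ in the Malcev Lie algebra of $\pi_1(\Sigma_{g,1})$. Lift the $\tilde x_i$ further to the Malcev Lie algebra of $\Pi$. The identity persists, since it only remains to check it in $H_1(\Pi;\Q)$, where a product of two elements of the radical of $\fg_g$ acts by zero. Thus $\sum_i\tilde P_i\cdot F(\tilde x_i)=0$. Take the class of this equation in the $k$-th graded piece of $\fg_{g+1}$. As $(a,a)$ commutes with $\Lambda^3H_g$, we obtain the statement.
\end{proof}

\begin{cor}\label{cor:inv}
The images of the following maps consist of $\Sp_{g+1}$-invariants:
\begin{enumerate}
\item $H^k(\GC_g)\to H^k(\GC_{g+1})$, for $k>0$ and $g\geq1$;
\item $\fr_g\to\fr_{g+1}/\fm_{g+1}$, for $g\geq2$;
\item $\fn_g\to\fu_{g+1}$, for $g\geq4$.
\end{enumerate}
\end{cor}

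\begin{proof}
For $x\in H_g$, the element $(x,a)\in\fsp_{g+1}$ maps $\GC_g$ to $\GC_g^a$. By Proposition \ref{prop:key} it kills the first two images. By Proposition \ref{prop:push} it kills the third. All three images are fixed by $\Sp(K)$, so they are killed by $(x,b)$ too. The elements $(x,a)$ and $(x,b)$ generate $\fsp_{g+1}$.
\end{proof}

Thus one handle suffices for all non-trivial isotypic components. The transfer will deal with the invariants.

\section{The transfer}\label{sec:transfer}

For $\lambda\in H_g^*$, let $\pi_\lambda:\GC_g\to\GC_g$ be the sum over all ways of deleting one decoration $x$ from a vertex $v$, with coefficient
\[
(\val(v)-3)\,\lambda(x).
\]
The valence is taken before the deletion, and $x$ is first moved to the front of the ordering. This map has degree $1$ and weight $-1$.

\begin{lemma}\label{lem:pi}
The map $\pi_\lambda$ is a derivation of the bracket, anticommutes with $d$, and vanishes on trivalent graphs.
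\end{lemma}

\begin{proof}
The pairing operation does not change valences. So $\pi_\lambda$ anticommutes with $d_p$ and is a derivation of the bracket. For $d_s$, consider a vertex which carries $x$ and $k$ other half-edges or decorations. Fix a partition of these $k$ objects into parts of sizes $k_1,k_2\geq2$. Deleting $x$ and then splitting gives the coefficient $k-2$. Splitting first, with $x$ on either side, gives $(k_1-1)+(k_2-1)=k-2$, with the opposite sign. In all other splittings $x$ lands on a trivalent vertex, where the coefficient is zero.
\end{proof}

Define a derivation $\pi_\lambda$ of $\T_g$ by $\pi_\lambda(\Lambda^3H_g)=0$ and $\pi_\lambda(sr)=\pi_\lambda\eta_r\in\Lambda^3H_g$. Checking on generators, we see that it anticommutes with $d$ and commutes with $\iota$.

Now put $n=\alpha_{g+2}$, and write $\pi_n$ for the operator attached to the coordinate function of $n$ on $H_{g+2}$. For $1\leq j\leq g+1$ let $\tau_j=(n,[\alpha_j,\beta_j])$, and let $\tau=\sum_j\tau_j$. Let
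\[
\sigma:\GC_{g+1}\to\GC_{g+2}
\]
be the sum over all ways of adding a decoration $n$ to a vertex.

\begin{lemma}\label{lem:sigma}
For a suitable overall sign of $\sigma$ we have
\[
d\sigma+\sigma d=[\tau,-],\qquad \pi_n\sigma=\pm W\quad\text{in weight }W.
\]
There is also a map $\sigma:\T_{g+1}^0\to\T_{g+2}^{-1}$ with $d\sigma=[\tau,-]$ and $\pi_n\sigma=\pm W$.
\end{lemma}

\begin{proof}
Since $n$ is orthogonal to $H_{g+1}$, the map $\sigma$ anticommutes with $d_p$. The only terms of $d_s\sigma$ which are not cancelled by $\sigma d_s$ are those in which $n$ sits on a new trivalent vertex. This vertex either subdivides an edge, or it carries a second decoration. Terms of the first kind come from both ends of the edge, with opposite signs. Terms of the second kind add up to $\pm[\tau,-]$. The second identity is the formula $W=\sum_v(\val(v)-2)$.

For a tripod $\theta\in\Lambda^3H_{g+1}$, the first identity shows that $r=\tau\wedge\theta$ lies in $R_{g+2}$ and that $\eta_r=\sigma\theta$. Send $\theta$ to $sr$, and extend as a derivation to $\T^0_{g+1}$. Both identities then hold, since they hold on generators.
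\end{proof}

Let $s_j\in\Sp_{g+1}$ exchange the $j$-th and the last handle.

\begin{prop}\label{prop:transfer}
Let $\gamma$ be a cocycle of weight $W$ in $\GC_g$, or an element of weight $W$ in $\T_g^0$. Suppose that, in genus $g+1$,
\[
\gamma=s_j\gamma+m_j+d\xi_j\qquad(1\leq j\leq g+1).
\]
Then $u=\sigma\gamma-\sum_j[\tau_j,\xi_j]$ satisfies
\[
du=\sum_j[\tau_j,m_j],\qquad \pi_nu=\pm W\gamma .
\]
In the case of graphs, $u$ lies in $\GC^n_{g+1}$.
\end{prop}

\begin{proof}
The element $s_j\gamma$ involves neither the $j$-th nor the $(g+2)$-nd handle. In the graph complex this gives $[\tau_j,s_j\gamma]=0$, so
\[
du=\sum_j[\tau_j,\gamma-d\xi_j]=\sum_j[\tau_j,m_j].
\]
Moreover $\pi_n\tau_j=0$ and $\pi_n\xi_j=0$, so $\pi_nu=\pi_n\sigma\gamma$.

In $\T_{g+2}$ the bracket $[\tau_j,s_j\gamma]$ is not zero but has a canonical primitive, and the formula for $u$ is to be read with these primitives subtracted. Namely, for a tripod $\theta$ which avoids the two handles, $r=\tau_j\wedge\theta$ lies in $R_{g+2}$ and has $\eta_r=0$. Extend $\theta\mapsto sr$ to a derivation $\sigma_j$ on the free Lie algebra on these tripods. Then $d\sigma_j=[\tau_j,-]$ and $\pi_n\sigma_j=0$. So
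\[
u=\sigma\gamma-\sum_j[\tau_j,\xi_j]-\sum_j\sigma_js_j\gamma
\]
has the two required properties.
\end{proof}

\section{Proof of Theorems \ref{thm:one} and \ref{thm:two}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\gamma\in\GC_g$ be a cocycle of degree $k>0$ and weight $W$. By Corollary \ref{cor:inv}(1), Proposition \ref{prop:transfer} applies with all $m_j=0$. We obtain a cocycle $u\in\GC_{g+1}^n$ of degree $k-1$ with $\pi_nu=\pm W\gamma$.

Now apply Proposition \ref{prop:key} in genus $g+1\geq2$. It gives $u=m+d\xi$ in $\GC_{g+2}$, where $m$ is a Lie polynomial in tripods, equal to zero if $k>1$. All graphs in $m$ are trivalent. By Lemma \ref{lem:pi},
\[
\pm W\gamma=\pi_nu=-d\pi_n\xi .
\]
Since $W\geq1$, the cocycle $\gamma$ is exact in $\GC_{g+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Lemma \ref{lem:cap} gives $\fh_g\cap\fm_{g+2}\subset\fr_g$. Conversely, let $\gamma\in\GC_g$ be a cocycle of degree zero and weight $W$. By Corollary \ref{cor:inv}(2) there are $m_j\in\T^0_{g+1}$ of weight $W$ such that $\gamma-s_j\gamma-\iota m_j$ is exact. Proposition \ref{prop:transfer} provides $u\in\GC_{g+2}$ of degree $-1$ with
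\[
\pi_nu=\pm W\gamma,\qquad du=\iota\rho,\qquad\text{where }\rho=\sum_j[\tau_j,m_j]\in\T^0_{g+2}.
\]

We claim that $\rho$ vanishes in $\fu_{g+2}$. Choose a tripod $\theta_j\in\Lambda^3H_{g+1}$ and a vector $x_j\in H_{g+1}$ with $\theta_j\cdot x_j=[\alpha_j,\beta_j]$. For instance, take $\theta_j=(\alpha_i,[\alpha_j,\beta_j])$ and $x_j=\beta_i$ for some $i\neq j$. Then $\tau_j=\theta_j\cdot(x_j,n)$, and so
\[
\rho=-\sum_jm_j\theta_j\cdot(x_j,n).
\]
The image of $\rho$ in $\fh_{g+2}$ is $-(\sum_jm_j\theta_j\cdot x_j,\,n)$. It vanishes because $\iota\rho$ is exact. Trees with exactly one leaf $n$ are the same as Lie words, so $\sum_jm_j\theta_j\cdot x_j=0$. The claim follows from Proposition \ref{prop:push} in genus $g+1\geq3$.

Write $\rho=d\eta$ with $\eta\in\T_{g+2}^{-1}$. Then $u-\iota\eta$ is a cocycle of degree $-1$, hence exact. Applying $\pi_n$, we find that $\pm W\gamma$ is cohomologous to $\iota\pi_n\eta$. As $\pi_n\eta\in\T^0_{g+2}$ is a Lie polynomial in tripods, the class of $\gamma$ lies in $\fm_{g+2}$.
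\end{proof}

\section{Proof of Theorem \ref{thm:three}}\label{sec:kernel}

Since $H^{-1}(\GC_h)=0$, the operators $\pi_\lambda$ map $H^{-1}(\T_h)$ into $\fn_h$. Together they form a map
\[
\pi:H^{-1}(\T_h)\to H_h\otimes\fn_h,
\]
which is equivariant for $\fsp_h\ltimes\fu_h$.

\begin{lemma}\label{lem:syz}
Let $h\geq4$ and $W\geq5$, and let $u\in H^{-1}(\T_h)$ have weight $W+1$. Then $\pi u$ vanishes in $H_h\otimes\fu_{h+3}$.
\end{lemma}

\begin{proof}
Let $a,b$ be the basis of the $(h+1)$-st handle. Define the \emph{level} of an element to be its weight, plus its number of letters $a$, minus its number of letters $b$. Brackets and differentials respect this grading. The series $(x,\mu)$ has level one and $(\mu,\mu)$ has level two. We give $\fp_h$ the corresponding grading.

Let $Z$ be the image of $\fn_{h+2}$ in $\fu_{h+3}$. By Corollary \ref{cor:inv}(3) it consists of invariants. In particular it lives in even weights, because $-1\in\Sp_{h+3}$ acts by the parity of the weight. It is stable under bracketing with $\Lambda^3H_{h+2}$, so it commutes with $\fu_{h+2}$. Let $Z_W$ be its part of weight $W$. Then $\pi$ induces an equivariant map
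\[
\bar\pi:H^{-1}(\widehat\T_{h+2})\to H_{h+2}\otimes Z_W,
\]
where $\fsp_{h+2}\ltimes\widehat\fu_{h+2}$ acts on the target only through the action of $\fsp_{h+2}$ on the first factor.

In $\fsp_{h+2}\ltimes\widehat\T_{h+2}$, the elements of degree $\leq-2$ and the cocycles of degree $-1$ killed by $\bar\pi$ form a dg ideal. Let $\E$ be the quotient. Then $H^0(\E)=\fsp_{h+2}\ltimes\widehat\fu_{h+2}$, and $\bar\pi$ embeds $H^{-1}(\E)$ into $H_{h+2}\otimes Z_W$. In particular, $H^{-1}(\E)$ is concentrated in levels $W$, $W+1$ and $W+2$.

Let $\T_h$ act on $\fp_h$ through $\fh_h$. Factor the inclusion of $\T_h$ as
\[
\T_h\to\mathsf P\xrightarrow{\ \sim\ }\T_h\ltimes\fp_h,
\]
where $\mathsf P$ is a minimal relative model. Its new generators of degree $1-k$ are given by the $k$-th relative Chevalley-Eilenberg homology. By the Hochschild-Serre spectral sequence, this is a subquotient of
\[
\bigoplus_{p+q=k,\ q\geq1}H_p^{\mathrm{CE}}(\T_h)\otimes H_q^{\mathrm{CE}}(\fp_h).
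\]
The first factor has level $p$. By \eqref{eq:p}, the second has level at most $q+1$. So the new generators of degrees $-1$ and $-2$ have level at most $3$ and $4$, respectively.

We extend $\T_h\to\E$ to a level preserving morphism $\mathsf P\to\E$. By Lemma \ref{lem:chi}, $\chi$ gives a morphism $\mathsf P\to\fsp_{h+1}\ltimes\widehat\fm_{h+1}$. On the new generators of degree zero, lift it to $\fsp_{h+1}\ltimes\widehat\T^0_{h+1}$.

Let $y$ be a new generator of degree $-1$. The image of $dy$ defines an element of $\widehat\fn_{h+1}$ of level at most $3$. In $\widehat\fu_{h+2}$ it becomes invariant, so its weight is even and equal to its level. Since $\fn_{h+2}$ vanishes in weight two, it becomes zero. We send $y$ to a primitive of the same level.

If $y$ has degree $-2$, the image of $dy$ is a cocycle of degree $-1$ and level at most $4<W$. It is therefore zero in $\E$. So we may send $y$, and all generators of lower degree, to zero.

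In $H(\mathsf P)=H(\T_h)\ltimes\fp_h$, the class $u$ commutes with $(x,t)$ for all $x\in H_h$. The image of $(x,t)$ in $H^0(\E)$ has the component $\pm(x,a)$ in $\fsp_{h+2}$. Hence $(x,a)\cdot\bar\pi u=0$. Now $\bar\pi u$ lies in $H_h\otimes Z_W$, and $(x,a)$ sends $v\in H_h$ to $\langle x,v\rangle a$. As $x$ is arbitrary, $\bar\pi u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Since $\fh_g$ embeds into $\fh_{g+5}$, the kernel of the stabilization lies in $\fn_g$. Conversely, let $\gamma\in\T^0_g$ represent an element of $\fn_g$ of weight $W$. If $W\leq4$, it vanishes in $\fu_{g+5}$, because the Johnson homomorphism is injective in weight $W$ in genus $g+5\geq12\geq3W$ (\cite{NW}, Theorem 1).

Let $W\geq5$. By Corollary \ref{cor:inv}(3) and Proposition \ref{prop:transfer}, there is a cocycle $u\in\T_{g+2}^{-1}$ of weight $W+1$ with $\pi_nu=\pm W\gamma$. Lemma \ref{lem:syz} with $h=g+2$ shows that $\gamma$ vanishes in $\fu_{g+5}$.
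\end{proof}

\section{Corollaries}

\subsection{Closed surfaces}
Let $g\geq2$. By \cite{FNW}, Theorem 1(ii), closing the surface induces a surjection
\[
\fsp_g\ltimes H(\GC_g)\to H(\fsp'\ltimes\GC_{(g)}).
\]
Its kernel $\mathfrak w_g$ is the graded Lie algebra of the fundamental group of the unit tangent bundle of the closed surface, in degree zero. Together with Felder's identification of the target in degree zero, Theorem \ref{thm:one} gives the following.

\begin{cor}\label{cor:closed}
For all $g\geq2$,
\[
\fr_{(g)}\cong H^0(\fsp'\ltimes\GC_{(g)})\cong\fsp_g\ltimes\big((\fh_g\cap\fm_{g+2})/\mathfrak w_g\big).
\]
\end{cor}

In positive degrees the closed and the bordered surface have the same cohomology. In genus one, Lemma \ref{lem:cap} and Theorem \ref{thm:one} give $\fr_1=\fh_1\cap\fm_4$.

\subsection{The size of the cohomology in positive degrees}
We finally show that Theorem \ref{thm:two} has content in every genus $g\geq2$.

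\begin{prop}\label{prop:size}
Let $g\geq2$ and $N\geq0$. For all sufficiently large $W$, the weight $W$ part of $H^{>0}(\GC_g)$ has dimension at least $W^Ng^W$.
\end{prop}

\begin{proof}
Give a graph of loop order $\ell$ the bidegree $(p,q)=(\ell+\#\alpha,\ \ell+\#\beta)$. It is preserved by $d$, and $W=p+q-2$. Let $e(p,q)$ be the Euler characteristic in bidegree $(p,q)$.

The $d_s$-complex of $\ell$-loop graphs with $r$ labelled decorations computes the weight zero compactly supported cohomology of $\mathcal M_{\ell,r}$, for $(\ell,r)\neq(1,1)$ \cite{CGP}. Let $z_\ell$ be the generating function of its equivariant Euler characteristics, written in the variables $P_i=1+p_i$, where $p_i$ are the power sums. Our decorations are odd and our degrees are shifted by one. So, apart from terms of weight one,
\[
\sum_{p,q}e(p,q)x^py^q=-\sum_{\ell\geq0}(xy)^\ell z_\ell\qquad\text{at }P_i=1-gx^i-gy^i .
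\]
The $z_\ell$ are computed in \cite{CFGP}, Theorem 1.1 and the formulas for $z_0,z_1$ which follow it. The terms of the right hand side which are not polynomial in $P_1$ are
\[
P_1\log P_1+\frac{xy}2\log P_1+\sum_{\ell\geq2}\frac{B_\ell}{\ell(\ell-1)}(xy)^\ell P_1^{1-\ell},
\]
where $B_\ell$ are the Bernoulli numbers. In the remaining terms, the coefficient of each power of $y$ is holomorphic for $|x|<g^{-1/2}$. For $q\geq2$, the coefficient of $y^q$ in the displayed expression is
\[
\frac{x^qB_q(g/x)}{q(q-1)}\,(1-gx)^{1-q},
\]
with $B_q(-)$ the Bernoulli polynomial. Hence, for fixed $q$ and $p\to\infty$,
\[
e(p,q)=\Big(\frac{B_q(g^2)}{q!}+o(1)\Big)\,p^{q-2}g^{p-q}.
\]
We have $B_q(g^2)=B_q+q\sum_{0<j<g^2}j^{q-1}$. For $q$ divisible by four, $B_q$ is negative and grows factorially in absolute value. So $B_q(g^2)<0$ for some $q>N+2$. This bounds the cohomology of odd degree from below, and there is none in negative degrees.
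\end{proof}

\subsection{Outlook}
By Corollary \ref{cor:inv}, only symplectic invariants can survive the first stabilization. It would be interesting to know whether any do. Up to a regrading, $\GC_g$ is also the graph complex which \cite{FNW} attach to $\#^g(S^m\times S^m)$ minus a disc for odd $m$, so Theorem \ref{thm:two} holds for these complexes too. For even $m$ the decorations are even, and an edge can no longer be replaced by one of them. Our construction of $\Phi$ does not cover that case.

\begin{thebibliography}{CFGP}

\bibitem[Asa]{Asada} M. Asada, \emph{The faithfulness of the monodromy representations associated with certain families of algebraic curves}, J. Pure Appl. Algebra 159 (2001).

\bibitem[CEE]{CEE} D. Calaque, B. Enriquez, P. Etingof, \emph{Universal KZB equations: the elliptic case}, Progr. Math. 269 (2009).

\bibitem[CIW]{CIW} R. Campos, N. Idrissi, T. Willwacher, \emph{Configuration spaces of surfaces}, arXiv:1911.12281.

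\bibitem[CW]{CW} R. Campos, T. Willwacher, \emph{A model for configuration spaces of points}, arXiv:1604.02043.

\bibitem[CFGP]{CFGP} M. Chan, C. Faber, S. Galatius, S. Payne, \emph{The $S_n$-equivariant top weight Euler characteristic of $\mathcal M_{g,n}$}, arXiv:1904.06367.

\bibitem[CGP]{CGP} M. Chan, S. Galatius, S. Payne, \emph{Topology of moduli spaces of tropical curves with marked points}, arXiv:1903.07187.

\bibitem[CG]{CG} X. Z. Cheng, E. Getzler, \emph{Transferring homotopy commutative algebraic structures}, J. Pure Appl. Algebra 212 (2008).

\bibitem[Enr]{Enriquez} B. Enriquez, \emph{Elliptic associators}, Selecta Math. 20 (2014).

\bibitem[Fel]{Felder} M. Felder, \emph{Graph complexes and higher genus Grothendieck-Teichm\"uller Lie algebras}, arXiv:2105.02056.

\bibitem[FNW]{FNW} M. Felder, F. Naef, T. Willwacher, \emph{Stable cohomology of graph complexes}, arXiv:2106.12826.

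\bibitem[Hai97]{Hain97} R. Hain, \emph{Infinitesimal presentations of the Torelli groups}, J. Amer. Math. Soc. 10 (1997).

\bibitem[Hai20]{Hain20} R. Hain, \emph{Johnson homomorphisms}, EMS Surv. Math. Sci. 7 (2020), arXiv:1909.03914.

\bibitem[KRW]{KRW} A. Kupers, O. Randal-Williams, \emph{On the Torelli Lie algebra}, arXiv:2106.16010.

\bibitem[LV]{LV} P. Lambrechts, I. Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).

\bibitem[NW]{NW} F. Naef, T. Willwacher, \emph{The Johnson homomorphism, embedding calculus and graph complexes}, arXiv:2602.09915.

\bibitem[SW]{SW} P. \v Severa, T. Willwacher, \emph{Equivalence of formalities of the little discs operad}, Duke Math. J. 160 (2011).

\end{thebibliography}

\end{document}
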